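\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\U{\mathbf{U}}
\def\RR{\mathcal{R}}
\def\LL{\mathcal{L}}
\def\TC{\operatorname{TC}}

\begin{document}

\title{The characteristic polynomial of a random regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $d \geq 3$ and let $\phi$ be the characteristic polynomial of a uniformly random $d$-regular graph on $n$ vertices. We show that $\phi(t)/(t-d)$ is irreducible with high probability. The proof combines the recently established zero-free half-plane for Dedekind zeta functions with an entropy argument, which shows that the resolvent of the graph is equidistributed modulo large primes.
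\end{abstract}

\maketitle

\section{Introduction}

Fix $d \geq 3$, say $d=3$, and let $n \to \infty$ with $dn$ even. Let $\Gamma$ be a uniformly random simple $d$-regular graph on $n$ vertices, let $A$ be its adjacency matrix, and let $\phi(t) = \det(t-A)$. The constant vector contributes a factor $t-d$ to $\phi$. Excluding any other factor has proved difficult. Even the factor $t$ resisted until the work of Huang~\cite{huang} and M\'esz\'aros~\cite{meszaros}.

For dense matrices with independent entries, Babai and Vu--Wood conjectured that the characteristic polynomial is almost always irreducible (see \cite{vu}). Eberhard~\cite{eberhard} proved this under the extended Riemann hypothesis (ERH), and unconditionally for certain entry distributions. Under ERH, Ferber, Jain, Sah, and Sawhney~\cite{FJSS} then treated dense symmetric matrices. Bary-Soroker, Garzoni, and Sodin~\cite{BGS} asked what happens for matrices with much less randomness, and treated tridiagonal matrices. Here we answer the question for random regular graphs of every fixed degree.

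\begin{theorem}\label{main}
Let $d \geq 3$ and $K>0$. Then $\phi(t)/(t-d)$ is irreducible over $\Q$ with probability $1 - O_{d,K}((\log n)^{-K})$.
\end{theorem}

\begin{corollary}
With the same probability the spectrum of $\Gamma$ is simple, and every eigenvalue $\lambda \neq d$ has degree $n-1$. The coordinates of the corresponding eigenvector satisfy no rational linear relation except that they sum to zero. In particular they are nonzero and distinct.
\end{corollary}

Indeed, a rational vector orthogonal to one nontrivial eigenvector is orthogonal to all its Galois conjugates, so it is constant.

\subsection{Method}

Like \cite{eberhard, FJSS, BGS}, we start from the principle of Breuillard and Varj\'u~\cite{BV}: each irreducible factor of $\phi$ has on average one root modulo a large prime $p$. So we must show that $A$ has on average only one eigenvalue in $\F_p \setminus \{d\}$.

The difficulty is the size of $p$. The prime ideal theorem requires $p$ to exceed a large power of $n$. A row of a dense matrix carries about $n$ bits, so it can equidistribute modulo such a prime by itself. A row of $A$ carries only $O(\log n)$ bits, and the counting arguments of \cite{huang, meszaros} are confined to small primes. There is also no analogue of the transfer matrices available in the tridiagonal case.

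We study instead the resolvent $G = (\alpha - A)^{-1}$ over $\F_p$, restricted to the endpoints of a few random edges, and we follow its Shannon entropy as vertices are deleted. The rows of $G$ satisfy the linear relation $\alpha \xi_v = \sum_{x \sim v} \xi_x$. If the rows around a vertex are correlated beyond this relation, then every new vertex adds entropy, and this cannot go on for long. If they are not, then the relation forces the entries of $G$ to be either deterministic or uniform. A second use of the same inequality excludes the deterministic case.

Several ideas here are borrowed. Comparing $n$ with $n-2$ vertices is the cavity scheme of Aizenman, Sims, and Starr~\cite{ASS}. Conditioning on random sites to remove correlations is known as pinning (see \cite{CKPZ}). The comparison of star and edge entropies is modelled on Backhausz and Szegedy~\cite{BSz}. Lemma~\ref{sums} is a variant of an argument going back to Fournier~\cite{fournier}.

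\subsection{The local problem}

Throughout let
\[
L = \log n, \qquad P = \exp(L^2), \qquad \ell = \log 2P.
\]
Let $\pi$ be the probability measure on primes $p \in (P, 2P]$ with weights proportional to $\log p$. Almost all of the paper is devoted to the following theorem.

\begin{theorem}\label{local}
Let $k \in \{1,2\}$ and $K>0$. For each simple $d$-regular graph $\Gamma$ on $n$ vertices and each prime $p \in (P,2P]$ let $\RR(\Gamma,p) \subset \F_p \setminus \{d\}$. Assume that
\begin{enumerate}[(a)]
\item $\dim_{\F_p} \ker(\alpha - A) \geq k$ for all $\alpha \in \RR(\Gamma,p)$;
\item $\E_{p \sim \pi} |\RR(\Gamma,p)| \leq 3$ for every $\Gamma$.
\end{enumerate}
Then for $\Gamma$ uniform, $p \sim \pi$ independent, and $n$ large,
\[
\E |\RR(\Gamma,p)| \leq 1_{k=1} + L^{-K}.
\]
\end{theorem}

\subsection{Dependence on other results}

We use two deep results. The first enters only in Section~\ref{sec:global}, and plays no part in Theorem~\ref{local}.

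\begin{fact}[Cureton--Thorner~\cite{CT}]\label{qrh}
There is a constant $\theta<1$ such that no Dedekind zeta function has a zero with real part greater than $\theta$.
\end{fact}

One may take $\theta = 31/32$. This result is very recent, and we quote it as stated in \cite[Section~3.1]{CGHN}. It is of course implied by ERH.

\begin{fact}[Huang--Yau~\cite{HY}]\label{hy}
With probability $1 - O(n^{-1/2})$, all eigenvalues of $A$ but the largest have absolute value at most $2\sqrt{d-1}+o(1)$, and every unit eigenvector $u$ satisfies $\|u\|_\infty \leq L^{O(1)} n^{-1/2}$.
\end{fact}

A subspace of dimension $m$ contains a unit vector with a coordinate at least $(m/n)^{1/2}$. So the second assertion bounds all multiplicities by $L^{O(1)}$, and this is our only use of it.

\subsection{Galois groups}

One expects the Galois group of $\phi(t)/(t-d)$ to be $S_{n-1}$. We prove only that it is transitive. To obtain $A_{n-1}$ as in \cite{eberhard} one would need a joint version of Theorem~\ref{uniform} for six values of $\alpha$.

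\subsection{Notation}

The letters $c, C$ denote positive constants depending only on $d$, and $X \lesssim Y$ means $X \leq CY$. We always assume $n$ is large. A quantity is \emph{polylogarithmic} if it is $L^{O(1)}$, and \emph{negligible} if it is $O(n^{-\delta})$ for some fixed $\delta>0$.

We write $\|\cdot\|$ for total variation distance, $H$ for entropy, $I$ for mutual information, and
\[
\TC(X_1,\dots,X_k) = \textstyle\sum_i H(X_i) - H(X_1,\dots,X_k).
\]
The \emph{information} $\iota(X)$ is the random variable $-\log \P(X = x)$ evaluated at $x = X$. We use the following standard facts, and their conditional forms.

\begin{enumerate}[(E1)]
\item If the laws of $(X,Y)$ and $(X',Y')$ are within $\eps$, and $X,X'$ take values in a set of size $e^B$ with $B \geq 1$, then $|H(X \mid Y) - H(X' \mid Y')| \lesssim B\eps^{1/2}$ (see \cite{AF}).
\item If $Y$ is a function of $X$ then $\E|\iota(X) - \iota(Y)| = H(X \mid Y)$.
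\item For any probability measure $Q$ we have $\E(\iota(X) + \log Q(X))_+ \leq 1$, because the exponential of the bracket has mean at most $1$. Hence
\[
\E\left|\iota(X_1,\dots,X_k) - \textstyle\sum_i \iota(X_i)\right| \leq \TC(X_1,\dots,X_k) + 2.
\]
\end{enumerate}
Every variable whose entropy we take has at most $\exp(L^{O(1)})$ values. Altering it on a negligible event therefore has a negligible effect on entropies, and on informations in $L^1$. We use this without comment, and we set variables to zero where they are undefined.

\section{Global to local}\label{sec:global}

Here we deduce Theorem~\ref{main} from Theorem~\ref{local}.

\begin{proposition}\label{pit}
Let $g \in \Z[t]$ be a product of $j$ distinct monic irreducible polynomials. Assume that $\deg g \leq n$, that all roots of $g$ lie in $[-d,d]$, and that $g(d) \neq 0$. Then
\[
\E_{p \sim \pi} |\{\alpha \in \F_p \setminus \{d\} : g(\alpha) = 0\}| = j + O(P^{-c}).
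\]
\end{proposition}

\begin{proof}
By Fact~\ref{qrh} and the explicit formula of Lagarias and Odlyzko~\cite{LO}, every number field $F$ satisfies
\[
\sum_{N\mathfrak p \leq x} \log N\mathfrak p = x + O\left(x^\theta \log x \,(\log|\Delta_F| + [F:\Q]\log x)\right).
\]
Apply this at $x = P$ and $x=2P$ to the field defined by each factor of $g$. Its discriminant is at most $|\Delta_g| \leq (2d)^{n^2}$, and ideals of nonprime norm contribute $O(nP^{1/2})$. For $p \nmid \Delta_g$ the ideals of norm $p$ in these fields correspond bijectively to the roots of $g$ in $\F_p$. Only $O(n^2)$ primes divide $g(d)\Delta_g$.
\end{proof}

The graph $\Gamma$ is connected outside a negligible event. Let $\RR$ be empty if it is not. For connected $\Gamma$ the polynomial $\psi = \phi/(t-d)$ does not vanish at $d$.

First let $g$ be a product of two distinct irreducible factors of $\psi$ if there are two, and otherwise the only irreducible factor. Let $\RR(\Gamma,p)$ be the set of roots of $g$ in $\F_p \setminus \{d\}$. Proposition~\ref{pit} and Theorem~\ref{local} with $k=1$ show that $\psi$ has two distinct irreducible factors with probability $O(L^{-K})$.

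Next let $g$ be a repeated irreducible factor of $\psi$ if there is one, and otherwise $g=1$. Since $A$ is real symmetric, $g$ divides every minor of $t-A$ of order $n-1$. Hence $\alpha - A$ has corank at least $2$ at each root $\alpha$ of $g$ mod $p$. The case $k=2$ shows that $g \neq 1$ with probability $O(L^{-K})$. This proves Theorem~\ref{main}.

\section{The local problem, part 1: the resolvent at random edges}

\subsection{Admissible triples}

We work in the configuration model (see \cite{wormald}). A \emph{configuration} on $V$ is a perfect matching of the set $V \times [d]$ of half-edges. A half-edge is regarded as a directed edge: its tail is its own vertex and its head is the vertex of its partner. A \emph{random edge} means a uniformly random half-edge. To \emph{switch} two half-edges is to exchange their partners. Let $\U$ be the uniform measure on configurations. Then $\U(\text{simple}) \gtrsim 1$, and conditioning on simplicity gives the uniform regular graph. We allow $|V| = n - L^{O(1)}$, keeping $L$ and $P$ unchanged.

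Let $\rho = 10(d+1)$. Call a configuration \emph{typical} if it is simple and
\begin{enumerate}[(T1)]
\item all eigenvalues but the largest have absolute value at most $d - c_0$;
\item all eigenvalues have multiplicity at most $r = L^{C}$;
\item every set of $k \leq c_0 n$ vertices spans at most $(1 + \frac1{4(d+1)})k$ edges;
\item all but $n^{1/2}$ edges have a tree as their $\rho$-neighbourhood.
\end{enumerate}
For suitable constants, the simple configurations that are not typical have negligible measure. For (T1) and (T2) this is Fact~\ref{hy}, and for (T3) and (T4) it is a standard first moment calculation.

We will have to condition on $\alpha$ being an eigenvalue, so $\alpha$ must be allowed to depend on $\Gamma$. A random triple $(\Gamma,p,\alpha)$ with $\alpha \in \F_p$ is \emph{admissible} if $\Gamma$ is simple outside a negligible event and, for all $\gamma$ and $q$,
\begin{equation}\label{adm}
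\P(\Gamma = \gamma) \leq L^{O(1)}\, \U(\gamma), \qquad
\P(\Gamma = \gamma,\ p = q) \leq n L^{O(1)}\, \U(\gamma)\pi(q).
\end{equation}
Conditioning on an event of probability at least $L^{-O(1)}$ preserves admissibility.

\begin{lemma}\label{corank}
If $(\Gamma,p,\alpha)$ is admissible then, outside a negligible event, $\Gamma$ is typical and $\dim_{\F_p} \ker(\alpha - A) \leq r$.
\end{lemma}

\begin{proof}
Typicality follows from the first bound in \eqref{adm}. The discriminant of the square-free part of $\phi$ has $O(n^2)$ prime factors. By the second bound, $p$ is one of them with negligible probability. For every other $p$, the roots of $\phi$ mod $p$ have multiplicity at most $r$.
\end{proof}

\subsection{Supports}

Call a family of edges \emph{scattered} if they are pairwise at distance greater than $\rho$ and their $\rho$-neighbourhoods are trees. In a typical graph, polylogarithmically many random edges are scattered outside a negligible event.

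\begin{lemma}\label{support}
Let $\Gamma$ be typical and let $f : V \to \F_p$ be nonzero. If $(\alpha - A)f$ is supported on the endpoints of a scattered family of edges, then $f$ has support of size at least $c_1 n$.
\end{lemma}

\begin{proof}
Suppose the support $U$ has size at most $c_0 n/(d+1)$. Take a connected component of the graph formed by the edges meeting $U$. Say it has $k$ vertices, of which $u$ lie in $U$ and $b$ are leaves. Then $k \leq (d+1)u$. A leaf lies outside $U$ and has exactly one neighbour in $U$, so it is an endpoint of a scattered edge. By (T3),
\[
u - b \leq \textstyle\sum_x (\deg x - 2) \leq k/(2d+2) \leq u/2.
\]
Hence $k \leq (2d+2)b \leq (4d+4)m$, where $m$ is the number of scattered edges meeting the component. If $m \geq 2$ then connectedness gives $k \geq m\rho/2$, which is impossible. So $m=1$, and the component is a tree with at most two leaves. But it has a vertex of degree $d \geq 3$.
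\end{proof}

\begin{lemma}\label{detect}
\textup{(a)} Let $W$ be a vector space of dimension at most $k$, where $k \geq L$. Let $\chi_1,\chi_2,\dots$ be independent random linear functionals with $\P(\chi_i(w) \neq 0) \geq c$ for every $w \neq 0$. Then outside a negligible event the first $Ck$ of them have trivial common kernel.

\textup{(b)} Let $M_0$ be a symmetric matrix over $\F_p$. Suppose no nonzero vector in its kernel vanishes on a set $T$ of coordinates. Subtract independent uniform elements of $\F_p$ from the diagonal entries in $T$. The result is singular with probability at most $|T|/p$.
\end{lemma}

\begin{proof}
In (a), while the common kernel is nontrivial each functional reduces its dimension with probability at least $c$. Apply Chernoff's bound. In (b), choose $T' \subset T$ such that restriction to $T'$ is an isomorphism on the kernel. The rows outside $T'$ form a basis of the row space, so by symmetry the corresponding principal minor is nonzero. Thus the determinant is a nonzero polynomial of degree at most $|T|$ in the subtracted elements.
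\end{proof}

\subsection{The resolvent}

Let $(\Gamma,p,\alpha)$ be admissible. Choose $a = \lceil Cr \rceil$ random edges, called \emph{anchors}, and uniform $z_1,\dots,z_a \in \F_p$. Let $Z$ be the diagonal matrix with $z_i$ at the tail of the $i$th anchor, and put
\[
M = \alpha - A - Z, \qquad G = M^{-1}, \qquad \Theta = (p,\alpha,z_1,\dots,z_a).
\]
By the last three lemmas $M$ is invertible outside a negligible event.

Choose further random edges $e_1,e_2,\dots$, called \emph{pins}. For a list $\mathbf x$ of vertices, $G[\mathbf x]$ denotes the corresponding submatrix of $G$, indexed by positions in the list. It does not record the names of the vertices. Given $s$, let $\mathbf b$ list the $N = 2a+2s$ endpoints of the anchors and of $e_1,\dots,e_s$, and define
\[
\Sigma_s = (\Theta, G[\mathbf b]), \qquad \xi_x = (G_{xy})_{y \in \mathbf b} \in \F_p^N.
\]
Let $D(\mathbf x)$ be the pair consisting of $(\xi_x)_{x \in \mathbf x}$ and $G[\mathbf x]$.

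These data behave well under local changes. Let $J$ be the matrix whose columns are the coordinate vectors of a list $\mathbf x$. If $M' = M + J\Delta J^T$ has inverse $G'$, then
\begin{equation}\label{woodbury}
G'[\mathbf x] = (1 + G[\mathbf x]\Delta)^{-1} G[\mathbf x].
\end{equation}
Thus $G[\mathbf x]$ and $G'[\mathbf x]$ determine each other once $\Delta$ is known.

Call the $2 \times 2$ block of $G$ between two distinct pins a \emph{cross block}. Put
\[
h(s) = H(\Sigma_s \mid \Theta), \qquad \lambda = \E \log p.
\]
Let $b(s)$ be the entropy of one cross block of $\Sigma_{s+2}$ given everything else in $\Sigma_{s+2}$. The pins are exchangeable, so
\begin{equation}\label{hb}
h(s') \leq \tfrac12 s'^2\, b(s) + C(s+a)s'\ell \qquad (s' \geq s+a).
\end{equation}
To see this, first record the diagonal blocks and all entries involving an anchor or one of $e_1,\dots,e_s$. Also $h$ is nondecreasing, and $h(3s) \lesssim h(s)$ for $s \geq 2$, because $O(1)$ sets of $s$ pins cover all pairs among $3s$ pins.

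The main assertion is that cross blocks are almost uniform.

\begin{theorem}\label{uniform}
Let $(\Gamma,p,\alpha)$ be admissible and let $K$ be fixed. Then $b(s) \geq 4\lambda - L^{-K}$ for all $s \leq L^K$.
\end{theorem}

This is proved in Sections~\ref{sec:ineq} and~\ref{sec:full}. First we show that it suffices.

\subsection{Counting eigenvalues}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $m = \E|\RR(\Gamma,p)|$, and assume $m \geq L^{-K}$. Choose $(\Gamma,p,\alpha)$ with $\Gamma$ simple and $\alpha \in \RR(\Gamma,p)$, with probability proportional to $\U(\Gamma)\pi(p)$. This triple is admissible, by hypothesis (b) and the bound $|\RR| \leq n$.

Let $T = \lceil 4\ell \rceil$. Take $T$ \emph{batches} of pins. Each batch consists of three \emph{groups}, and each group consists of $\lceil Cr \rceil$ pairs of pins. Let $s$ be the total number of pins. For $X \in \{0,1\}^T$ let $\Gamma^X$ be obtained by switching every pair in every batch $i$ with $X_i = 1$. This is a measure-preserving action of $\{0,1\}^T$ on configurations equipped with pins on distinct edges.

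Switching the $j$th pair adds a symmetric matrix $E_j$ to $A$, and switching it back adds $-E_j$. If the pair is $(x,y),(x',y')$, with distinct endpoints, then $(E_j f)(y) = f(x') - f(x)$. For fixed $p$ and $\alpha$, call a configuration with pins \emph{good} if
\begin{itemize}
\item it is simple, the pins are scattered, and $\dim\ker(\alpha - A) \geq k$;
\item for every nonzero $f \in \ker(\alpha - A)$, every group contains a pair with $E_j f \neq 0$.
\end{itemize}
Our random configuration is good outside a negligible event. Indeed, by Lemma~\ref{support} a nonzero $f$ in the kernel vanishes on at most $(1-c)n$ vertices. Since $\alpha \neq d$, it is not a nonzero constant on any closed neighbourhood. So it takes every value at most $(1-c)n$ times, and Lemma~\ref{detect}(a) applies.

Let $\sigma$ be the proportion of $X$ for which $\Gamma^X$ is good. Under $\U$, for fixed $p$ and $\alpha$, the mean of $1_{\rm good}/\sigma$ is the probability that $\sigma > 0$. This is at most $\U(\text{simple})$, since switching scattered pins preserves simplicity. Summing over $\alpha \in \F_p$, we find that our random triple satisfies
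\begin{equation}\label{mass}
m\, \E\, \frac{1_{\rm good}}{p\sigma} \leq 1.
\end{equation}

We now bound $\sigma$ in terms of $B = G[\mathbf b]$. We have $\alpha - A(\Gamma^X) = M - J\Delta_X J^T$, where $J$ corresponds to $\mathbf b$. The matrix $\Delta_X$ is symmetric, has one diagonal block for each anchor and each pair, and is determined by $X$ and $\Theta$. Restriction to $\mathbf b$ identifies the kernel with
\[
W_X = \{u \in \F_p^N : u = B\Delta_X u\}.
\]
Suppose $X_i = 1$, and let $\mathcal J$ be the set of coordinates belonging to batch $i$. If $\Gamma^X$ is good then
\begin{equation}\label{goodX}
\begin{gathered}
\dim W_X \geq k, \text{ and for each nonzero } u \in W_X \\
\text{the vector } \Delta_X u \text{ is nonzero on all three groups in } \mathcal J.
\end{gathered}
\end{equation}

We claim that if the three blocks $B_{12},B_{13},B_{23}$ between these groups are uniform, with the rest of $B$ fixed, then \eqref{goodX} has probability at most $1/(p^k-1)$. The rows of $1 - B\Delta_X$ outside $\mathcal J$ are fixed. If they are dependent, there is $y \neq 0$ vanishing on $\mathcal J$ with $y = \Delta_X By$, and $u = By$ violates \eqref{goodX}. Otherwise exactly $p^{|\mathcal J|}$ vectors $u$ are annihilated by these rows. Fix one for which the three parts $y_1,y_2,y_3$ of $\Delta_X u$ in $\mathcal J$ are nonzero. Then the linear map
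\[
(B_{12},B_{13},B_{23}) \mapsto (B_{12}y_2 + B_{13}y_3,\ B_{12}^T y_1 + B_{23}y_3,\ B_{13}^T y_1 + B_{23}^T y_2)
\]
is onto. For if $(w_1,w_2,w_3)$ annihilates the image, then $w_i y_j^T + y_i w_j^T = 0$ for $i \neq j$. So $w_i = t_i y_i$ with $t_i + t_j = 0$ for $i \neq j$, and all $t_i$ vanish because $p$ is odd. Hence $u \in W_X$ with probability $p^{-|\mathcal J|}$. The expected number of such $u$ in $W_X$ is therefore at most $1$, while \eqref{goodX} requires $p^k-1$ of them. This proves the claim.

Let $\eps = L^{-K-1}$. The joint entropy of all the cross blocks, given the rest of $\Sigma_s$, is at least $\binom s2 b(s-2)$. By Theorem~\ref{uniform} and Pinsker's inequality, we may replace them by independent uniform blocks at a cost of $o(\eps^2)$ in total variation. Thus outside an event of probability $\eps^2$ the configuration is good and $\sigma \leq \tilde\sigma$, where
\[
\E\, p\tilde\sigma \leq \E\left(p2^{-T} + p/(p^k-1)\right) \leq 1_{k=1} + \eps.
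\]
By Jensen's inequality,
\[
\E\,\frac{1_{\rm good}}{p\sigma} \geq \E\,\frac1{p\tilde\sigma + \eps} - \eps \geq \frac1{1_{k=1} + 2\eps} - \eps.
\]
Together with \eqref{mass} this gives $m \leq 1_{k=1} + O(\eps)$.
\end{proof}

\section{The local problem, part 2: an entropy inequality}\label{sec:ineq}

In this section $(\Gamma,p,\alpha)$ is admissible, $S \geq \max(a,L^9)$ is a polylogarithmic integer, and $S \leq s \leq 2S$.

\subsection{Stars}

Choose a random vertex $v$, order its half-edges at random, and let $x_1,\dots,x_d$ be their heads. Put $w = x_d$. Order the other half-edges at $w$ at random, and let $y_1,\dots,y_{d-1}$ be their heads. Each of the edges involved is individually a random edge. From $MG = 1$ we have
\begin{equation}\label{harmonic}
\alpha\xi_v = \xi_{x_1} + \cdots + \xi_{x_d}.
\end{equation}
The correlation among these rows beyond \eqref{harmonic} is measured by
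\[
\Lambda(s) = \TC(\xi_v,\xi_{x_1},\dots,\xi_{x_{d-1}} \mid \Sigma_s).
\]

The pair $(x_1,x_2)$ is a step of the reversible walk $(A^2-d)/(d(d-1))$, which has a spectral gap by (T1). Applying this to level sets, every real function $f$ on a typical graph satisfies
\begin{equation}\label{poincare}
\E|f(v) - \bar f| \lesssim \E|f(x_1) - f(x_2)|,
\end{equation}
where $\bar f$ is the mean of $f$.

For given $\Gamma$, $\Theta$, anchors, and pins, the conditional information $\iota(\xi_v \mid \Sigma_s)$ is a function of the vertex $v$. Let $\bar\iota$ be its mean over vertices. Put
\[
R(s) = (d-1)(h(s+1) - h(s)) - (h(s+d-1) - h(s)).
\]

\begin{lemma}\label{fluct}
We have
\[
\E|\iota(\xi_v \mid \Sigma_s) - \bar\iota| + \E|\iota(\xi_v,\xi_w \mid \Sigma_s) - 2\bar\iota| \lesssim \Lambda(s) + 1.
\]
If $\mathbf f$ lists the endpoints of $d-1$ independent random edges, then
\[
\E|\iota(D(\mathbf f) \mid \Sigma_s) - 2(d-1)\bar\iota| \leq R(s) + C\Lambda(s) + C\ell.
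\]
\end{lemma}

\begin{proof}
Condition on $\Sigma_s$ throughout. By \eqref{harmonic}, the information of $(\xi_v,\xi_{x_1},\dots,\xi_{x_d})$ does not change if we omit either $\xi_{x_1}$ or $\xi_{x_2}$. Two applications of (E3) give $\E|\iota(\xi_{x_1}) - \iota(\xi_{x_2})| \leq 2\Lambda(s)+5$. The first assertion follows from \eqref{poincare}, (E3), and $I(\xi_v;\xi_w) \leq \Lambda(s)$.

For the second, $D(\mathbf f)$ consists of $2(d-1)$ rows $\xi_x$ and $O(1)$ further entries, and its entropy is $h(s+d-1) - h(s)$. Also $2H(\xi_v) \leq h(s+1) - h(s) + \Lambda(s)$. So the total correlation of the rows is at most $R(s) + C\Lambda(s) + C\ell$. Apply (E2), (E3), and the first assertion.
\end{proof}

\subsection{Entries near a vertex}

Say that $(\Gamma,p,\alpha)$ is \emph{$\eps$-stable} if, for two random edges $e,e'$, switching them changes the law of $(\Gamma,p,\alpha,e,e')$ by at most $\eps$. In that case put
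\[
\vartheta = h(S)/S^2 + \ell/S + \ell\eps^{1/2}.
\]
The next lemma says that entries of $G$ between nearby vertices carry no more fresh entropy than a generic entry does. The trivial bound $\ell$ would not suffice later.

\begin{lemma}\label{near}
If $(\Gamma,p,\alpha)$ is $\eps$-stable, then each of the following is $O(\vartheta)$:
\begin{enumerate}[(i)]
\item $H(G_{x_1x_2} \mid \Sigma_s, D(v,x_1), D(v,x_2))$;
\item $H(G_{x_1y_1} \mid \Sigma_s, D(v,w,x_1), D(v,w,y_1))$;
\item $H(G_{vx_1} \mid \Sigma_s, D(x_1), D(v,w))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditioning reduces entropy, so assume $s=S$. Let $k \asymp S$ be an even integer, a small multiple of $S$. Let $u_1,\dots,u_k$ be the heads of $e_1,\dots,e_k$, and let $T$ list the tails of $e_{k+1},\dots,e_S$. Form $M^\circ$ from $M$ by removing the edges $e_1,\dots,e_k$ and subtracting fresh uniform elements $z'$ from the diagonal on $T$. Form $M^*$ from $M^\circ$ by deleting the vertex $v$, or in case (ii) both $v$ and $w$. All entropies below are conditional on $\Theta$ and $z'$.

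Let $W$ be the space of $f$ such that $Mf$ is supported on $v$, $w$, and the endpoints of $e_1,\dots,e_k$. It has dimension at most $2k+2$ and does not depend on $T$. By Lemmas~\ref{support} and~\ref{detect}(a), outside a negligible event no nonzero $f \in W$ vanishes on $T$. If $z'$ is set to zero then the kernels of $M^\circ$ and $M^*$ lie in $W$, after extending by zero. So by Lemma~\ref{detect}(b) these matrices have inverses $G^\circ$ and $G^*$. By \eqref{woodbury} we may replace $G$ by $G^\circ$ throughout (i)--(iii).

By the Schur complement formula, $G^\circ_{xy} - G^*_{xy}$ is determined by the entries of $G^\circ$ among the deleted vertices and between them and $x,y$. In particular
\[
H(G^*[\mathbf b]) \leq h^* := h(S) + CS\ell.
\]
Now switch $e_i$ with an edge leading from a deleted vertex to an undeleted vertex $x$. This leaves $M^*$ unchanged and interchanges the roles of $x$ and $u_i$. By stability, such an \emph{interchange} alters the joint law by at most $\eps$ plus a negligible amount.

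In (i), the conditioning determines all entries of $G^*[\mathbf b,x_1,x_2]$ except $G^*_{x_1x_2}$, and it remains to bound the entropy of that entry. Interchange $x_1$ with $u_i$ and $x_2$ with $u_j$. By (E1) the entropy is at most $C\ell\eps^{1/2}$ plus the entropy of $G^*_{u_iu_j}$ given the other entries of $G^*[\mathbf b]$. These last entropies sum over $i<j$ to at most $h^*$. This proves (i), and (ii) is identical.

For (iii), let $\zeta_x$ and $\zeta_x^\circ$ be the rows of $G^*$ and $G^\circ$ at $x$, restricted to $T$. Put $\zeta = \zeta_{x_1}$ and $\mu = \zeta_{x_1} + \cdots + \zeta_{x_{d-1}}$. Block inversion gives
\[
\zeta_v^\circ = G_{vv}^\circ(\mu + \zeta_w), \qquad
\zeta_{x_1}^\circ = \zeta + G^\circ_{vx_1}(\mu + \zeta_w).
\]

The vectors $\beta_i = \mu + \zeta_{u_i}$ are linearly independent. Indeed, suppose $\sum t_i\beta_i = 0$, and put $t = \sum t_i$. Take the function $G^*(\sum_i t_i 1_{u_i} + t\sum_{j<d} 1_{x_j})$ and give it the value $t$ at $v$. It vanishes on $T$ and lies in $W$, so it is zero, and all $t_i$ vanish. In the same way $\mu + \zeta_w \neq 0$.

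The conditioning in (iii) determines $\zeta^\circ_{x_1}$, $\zeta_w$, $\mu$, and all $\zeta_{u_j}$. So it determines $\zeta$ modulo the line $\langle \mu + \zeta_w \rangle$, and $G^\circ_{vx_1}$ is then determined by $\zeta$, of which just one scalar is unknown. Interchange $w$ with $u_i$. Writing $Y_i = (\mu,\zeta_{u_1},\dots,\zeta_{u_i})$, we see that (iii) is at most $\tau_i + C\ell\eps^{1/2}$ for every $i$, where
\[
\tau_i = H(\zeta \mid Y_i,\ \zeta \bmod \langle\beta_i\rangle).
\]

Let $\psi_i = H(\zeta \mid Y_i,\ \zeta \bmod \langle\beta_1,\dots,\beta_i\rangle)$. The residues of $\zeta$ modulo $\langle\beta_i\rangle$ and $\langle\beta_1,\dots,\beta_{i-1}\rangle$ together determine $\zeta$, and each determines its residue modulo $\langle\beta_1,\dots,\beta_i\rangle$. By submodularity,
\begin{align*}
\psi_i &\geq \tau_i + H(\zeta \mid Y_i,\ \zeta \bmod \langle\beta_1,\dots,\beta_{i-1}\rangle)\\
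&\geq \tau_i + \psi_{i-1} - I(\zeta;\zeta_{u_i} \mid Y_{i-1}).
\end{align*}
Summing, and using $\psi_k \leq H(\zeta \mid Y_k)$, we get $\sum_{i>k/2}\tau_i \leq H(\zeta \mid Y_{k/2})$. Finally, interchanging $x_1$ with $u_j$ for $j \leq k/2$ gives
\[
H(\zeta \mid Y_{k/2}) \leq H(\zeta_{u_j} \mid \zeta_{u_1},\dots,\zeta_{u_{j-1}}) + CS\ell\eps^{1/2}.
\]
The first term on the right averages over $j$ to at most $2h^*/k$. Hence some $\tau_i$ is $O(\vartheta)$.
\end{proof}

Let $\mathbf h$ be the list $v,w,x_1,\dots,x_{d-1},y_1,\dots,y_{d-1}$.

\begin{lemma}\label{bethe}
If $(\Gamma,p,\alpha)$ is $\eps$-stable, then
\[
H(\Sigma_s, D(\mathbf h) \mid \Theta) \leq h(s+d-1) + R(s) - \tfrac12\Lambda(s) + C\vartheta.
\]
\end{lemma}

\begin{proof}
Condition on $\Sigma_s$ throughout. Put
\begin{align*}
g_1 &= H(D(v)), & I_1 &= I(D(v);D(x_1)),\\
g_2 &= H(D(v,w)) = h(s+1) - h(s), & I_2 &= \TC(D(v,x_1),\dots,D(v,x_{d-1}) \mid D(v)).
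\end{align*}
The row of $G$ at $x_d$ is determined by the rows at $v,x_1,\dots,x_{d-1}$. So by Lemma~\ref{near}(i),
\[
H(D(v,x_1,\dots,x_d)) \leq g_1 + (d-1)(g_2-g_1) - I_2 + C\vartheta.
\]
The star at $w$ has the same entropy, and the two stars share $D(v,w)$. By submodularity and Lemma~\ref{near}(ii),
\[
H(D(\mathbf h)) \leq g_2 + 2(d-2)(g_2-g_1) - 2I_2 + C\vartheta.
\]
Next,
\[
2(g_2-g_1) = g_2 - I_1 + H(G_{vx_1} \mid D(v),D(x_1)).
\]
By Lemma~\ref{near}(iii) the last term is at most $I(D(v,x_1);D(v,w) \mid D(v)) + C\vartheta$. By the chain rule and symmetry, this mutual information is at most $I_2/(d-2)$. Hence
\[
H(D(\mathbf h)) \leq (d-1)g_2 - (d-2)I_1 - I_2 + C\vartheta.
\]
To finish, note that $\Lambda(s) \leq \TC(D(v),D(x_1),\dots,D(x_{d-1})) \leq (d-1)I_1 + I_2$.
\end{proof}

\subsection{Deleting vertices}

Let $\Gamma_0 = \Gamma$. To get $\Gamma_{t+1}$ from $\Gamma_t$, choose $\mathbf h$ as above, delete $v$ and $w$, and join $x_i$ to $y_i$ for $i<d$ using the freed half-edges. Let $\mathbf f_t$ be the tuple of these $d-1$ new directed edges. The step \emph{succeeds} if $v \neq w$ and no $x_i$ or $y_i$ with $i<d$ lies in $\{v,w\}$. We run a polylogarithmic number $\tau$ of steps. Failure has negligible probability, and we condition on success.

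Suppose for a moment that $\Gamma_0$ has law $\U$. Then all successful histories are equally likely. A history is specified by the deleted vertices with their orderings, the configuration $\Gamma_\tau$, and the tuples $\mathbf f_{\tau-1},\dots,\mathbf f_0$. Given everything listed before it, $\mathbf f_t$ is uniform among tuples of distinct edges of $\Gamma_{t+1}$. In particular a loop or double edge of $\Gamma_t$ survives in $\Gamma_0$ with probability $1 - O(t/n)$.

For our admissible triple this has three consequences. First, each $(\Gamma_t,p,\alpha)$ is admissible. Second, let $\kappa_t$ be the mean relative entropy of the law of $\mathbf f_t$ given $(\Gamma_{t+1},p,\alpha)$, with respect to the uniform law. By \eqref{adm}, the history together with $(p,\alpha)$ has density at most $n^2P$ with respect to a uniform history, $p \sim \pi$, and uniform $\alpha$. The chain rule and convexity give
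\begin{equation}\label{kl}
\textstyle\sum_t \kappa_t \lesssim \ell.
\end{equation}
Third, switching the first two edges of $\mathbf f_{t-1}$ amounts to reordering the half-edges at $w$. By Pinsker's inequality, $(\Gamma_t,p,\alpha)$ is therefore $\eps$-stable with $\eps \lesssim \kappa_{t-1}^{1/2}$ plus a negligible amount. Here we set $\kappa_{-1}=1$.

A subscript $t$ will refer to $(\Gamma_t,p,\alpha)$. Let $\omega$ be the probability measure on the integers of $[S,2S]$ proportional to $(s-S)^2(2S-s)^2$, and put
\[
F_t = \sum_s \omega(s)\, h_t(s+d-1), \qquad \bar\Lambda_t = \sum_s \omega(s)\Lambda_t(s).
\]
Note that $F_t \asymp h_t(S) \lesssim S^2\ell$.

\begin{proposition}\label{master}
For $0 \leq T \leq \tau$,
\[
F_0 \geq F_T + \sum_{t<T}\left(\tfrac13\bar\Lambda_t - CF_t/S^2 - C/L\right) - SL^8.
\]
\end{proposition}

\begin{proof}
Outside a negligible event we may use the same anchors and pins in $\Gamma_t$ and $\Gamma_{t+1}$. Extend $M_{t+1}$ by the identity matrix on $\{v,w\}$. It then differs from $M_t$ by a known matrix supported on $\mathbf h$. By \eqref{woodbury}, the pair $(\Sigma_s,D(\mathbf h))$ at time $t$ determines $(\Sigma_s,D(\mathbf f_t))$ at time $t+1$.

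We compare $\mathbf f_t$ with a tuple $\mathbf f$ of independent random edges of $\Gamma_{t+1}$. For given $\Gamma_{t+1}$, $\Theta$, anchors, and pins, the information $\iota(D(\mathbf f) \mid \Sigma_s)$ is a function $j(\mathbf f)$. By the data processing inequality, up to a negligible error,
\[
H(D(\mathbf f_t) \mid \Sigma_s) \geq \E j(\mathbf f_t) - \kappa_t.
\]
Truncate both $j$ and its centre $2(d-1)\bar\iota$ at $CS\ell$. This can only decrease $\E j(\mathbf f_t)$, and it changes $\E j(\mathbf f)$ negligibly. For probability vectors $q,q'$ and $0<\delta<1$ we have, entrywise,
\[
|q-q'| \leq \delta q + 2\delta^{-1}\bigl(\sqrt q - \sqrt{q'}\bigr)^2,
\]
and $\sum(\sqrt q - \sqrt{q'})^2$ is at most the relative entropy. Apply this to the conditional laws of $\mathbf f$ and $\mathbf f_t$, with $\delta = L^{-3}$, after subtracting the centre from $j$. Lemma~\ref{fluct} gives
\[
H(\Sigma_s,D(\mathbf f_t) \mid \Theta) \geq h_{t+1}(s+d-1) - \delta\bigl(R_{t+1}(s) + C\Lambda_{t+1}(s) + C\ell\bigr) - CSL^5\kappa_t.
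\]

Compare this with Lemma~\ref{bethe} at time $t$, and average over $s$. The function $R_t$ is a fixed combination of second differences of $h_t$, and the second differences of $\omega$ are $O(S^{-3})$. Summing by parts,
\[
\left|\textstyle\sum_s \omega(s)R_t(s)\right| \lesssim h_t(3S)/S^2 \lesssim F_t/S^2 \lesssim \ell.
\]
Also $\vartheta_t \lesssim F_t/S^2 + 1/L + L^{11}\kappa_{t-1}$, since $\ell\kappa^{1/4} \lesssim 1/L + L^{11}\kappa$. Thus
\[
F_t - F_{t+1} \geq \tfrac12\bar\Lambda_t - C\delta\bar\Lambda_{t+1} - CF_t/S^2 - C/L - CSL^5(\kappa_{t-1} + \kappa_t).
\]
Sum over $t$, using \eqref{kl} and $\bar\Lambda_T \lesssim S\ell$.
\end{proof}

\section{The local problem, part 3: from some entropy to full entropy}\label{sec:full}

\subsection{Nearly independent summands}

\begin{lemma}\label{sums}
Let $X_0,\dots,X_d$ be random vectors in $\F_p^k$ such that $X_1 + \cdots + X_d = \alpha X_0$ with probability at least $1-\delta$. Let $Q_0,\dots,Q_d$ be probability measures. Suppose that for each $i \geq 1$ the law of $(X_j)_{j \neq i}$ is within $\delta$ of $\bigotimes_{j \neq i} Q_j$. Then there is a subspace $W$ such that each of $Q_1,\dots,Q_d$ is within $O(\delta^{1/2})$ of the uniform measure on a coset of $W$.
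\end{lemma}

\begin{proof}
We may assume $\delta$ is small. Write $y + Q$ and $y - Q$ for translates and reflections of a measure $Q$. Let $Y_m \sim Q_m$ be independent. For distinct $i,j \geq 1$ put $Y = \alpha Y_0 - \sum_{m \neq 0,i,j} Y_m$. Comparing the hypotheses for $i$ and $j$ gives
\[
\E\|Q_j - (Y - Q_i)\| \leq 3\delta.
\]
Since $d \geq 3$, any two of $Q_1,\dots,Q_d$ are close to reflections of a third, so they are within $O(\delta)$ of being translates. Resampling a third summand of $Y$, we deduce that $Q = Q_1$ satisfies
\[
\E\|Q - (y - y' + Q)\| \leq \eta^2
\]
for independent $y,y' \sim Q$, where $\eta = C\delta^{1/2}$.

Call $z$ a \emph{$t$-period} if $\|Q - (z+Q)\| \leq t$, and let $B$ be the set of $\eta$-periods. For some $y'$ we have $Q(y'+B) \geq 1-\eta$. If $z$ is a $\frac12$-period then $y'+B$ meets its translate by $z$, so $z \in B-B$ is a $2\eta$-period. Hence the $2\eta$-periods form a subgroup $W \supset B$. The measure $Q$ is within $2\eta$ of its average over $W$, which is within $\eta$ of the uniform measure on $y'+W$.
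\end{proof}

\subsection{Positive entropy}

\begin{proposition}\label{base}
For every admissible triple and every polylogarithmic $S \geq \max(a,L^9)$ we have $h(S) \geq cS^2$.
\end{proposition}

\begin{proof}
We first show that there is $c_2>0$ such that, for $s \in [S,2S]$,
\begin{equation}\label{either}
\Lambda(s) \geq c_2 \qquad\text{or}\qquad h(s+1) - h(s) \geq S.
\end{equation}
Suppose $\Lambda(s) < c_2$. Apply Pinsker's inequality and Lemma~\ref{sums} to \eqref{harmonic}. With probability at least $1/2$, the law of $\xi_v$ given $\Sigma_s$ is within $O(c_2^{1/4})$ of the uniform measure on an affine subspace.

For any nonzero $u \in \F_p^N$, the function $x \mapsto u \cdot \xi_x$ satisfies the hypothesis of Lemma~\ref{support}. So outside a negligible event the conditional law of $\xi_v$ gives mass at most $1 - c_1/2$ to every linear hyperplane. If $c_2$ is small, the affine subspace therefore has dimension at least $N-1$. Hence $h(s+1) - h(s) \geq H(\xi_v \mid \Sigma_s) \gtrsim N\ell$, which proves \eqref{either}.

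Now let $\eta>0$ be a small constant. If $F_t \leq \eta S^2$, then $h_t(s+1) - h_t(s)$ has $\omega$-average $O(\eta S)$, so $\bar\Lambda_t \geq c_2/2$ by \eqref{either}. The $t$th summand in Proposition~\ref{master} is then at least $c_2/10$. Take $\tau = S^3$. Let $T$ be the first time that $F_T > \eta S^2$, or $T = \tau$ if there is none. Then
\[
F_0 \geq \min(\eta S^2, c_2\tau/10) - SL^8 \geq \eta S^2/2. \qedhere
\]
\end{proof}

\subsection{Deterministic entries}

The next lemma shows that when $\Lambda$ is moderately small, the rows of $G$ have almost full entropy. The point is that even a few predictable columns would make all of $G$ predictable.

\begin{lemma}\label{dichotomy}
Let $S$ be a sufficiently large power of $L$, rounded to an integer, and let $S_2 = \lceil S^{5/4}\rceil$. Suppose that an admissible triple satisfies
\[
\Lambda(s) \lesssim S^{1/2}\ell, \qquad \Lambda(s_2) \lesssim S\ell
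\]
for some $s \in [S,2S]$ and $s_2 \in [S_2,2S_2]$. Then, with $N = 2a+2s$,
\[
H(\xi_v \mid \Sigma_s) \geq N\lambda - CS^{39/40}\ell.
\]
\end{lemma}

\begin{proof}
For $j \leq N$ consider the conditional law of the $j$th entry of $\xi_v$ given $\Sigma_s$ and the earlier entries. For a vertex $x$, let $Q_j(x)$ be this law evaluated at the actual $\Sigma_s$ and the earlier entries of $\xi_x$.

Condition on $\Sigma_s$ and the first $j-1$ entries of all the vectors in \eqref{harmonic}. Their $j$th entries then satisfy the hypothesis of Lemma~\ref{sums} with $k=1$, with the measures $Q_j(v),Q_j(x_1),\dots,Q_j(x_d)$, and with some least value $\delta_j$ of $\delta$. For each omitted $x_i$, the chain rule shows that the mean relative entropies with respect to the product measure sum over $j$ to $\Lambda(s)$. Put $\eps_j = \E\,\delta_j^{1/2}$. By Pinsker's inequality,
\[
\frac1N\sum_j \eps_j \leq C(S^{-1/2}\ell)^{1/4} \leq \eps := S^{-1/10}.
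\]

The only subspaces of $\F_p$ are $0$ and $\F_p$. So the mean distance from $Q_j(v)$ to the nearest point mass or uniform measure is $O(\eps_j)$. Call $x$ \emph{$j$-fixed} if $Q_j(x)$ has an atom of mass at least $1/2$. By Lemma~\ref{sums}, the probability that just one of $x_1,x_2$ is $j$-fixed is $O(\eps_j)$. By \eqref{poincare}, the smaller of the two classes of vertices has mean density $O(\eps_j)$.

Let $\LL_j$ be the event that most vertices are $j$-fixed. If $\sum_j \P(\LL_j) \leq \eps^{1/4}N$, then by the chain rule and (E1)
\[
H(\xi_v \mid \Sigma_s) = \sum_j \E H(Q_j(v)) \geq N\lambda - C\eps^{1/4}N\ell,
\]
as required. Suppose not. The anchors account for $o(\eps^{1/4}N)$ values of $j$. By averaging there is a $j$ belonging to a pin such that $\LL = \LL_j$ satisfies
\[
\P(\LL) \geq \eps^{1/4}/2, \qquad \eps_j \leq 4\eps^{3/4}\P(\LL).
\]
Let $y$ be the $j$th vertex of $\mathbf b$, let $e$ be its pin, and let $y'$ be the other endpoint of $e$. For a new random vertex $x$, guess that $G_{xy}$ is the mode of $Q_j(x)$. Conditional on $\LL$, the guess is wrong with probability $O(\eps^{3/4})$.

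Set $e$ aside and add new pins until there are $s_2$ in all. Write $\Sigma'$, $\xi'$, $\bar\iota'$ for the objects defined by this list. Relative to them $e$ is an independent random edge. So by Lemma~\ref{fluct},
\begin{equation}\label{rowinfo}
\E|\iota(\xi'_y \mid \xi'_{y'},\Sigma') - \bar\iota'| \lesssim S\ell.
\end{equation}

On the other hand, here is a randomized way to guess $\xi'_y$ from $\xi'_{y'}$ and $\Sigma'$. Guess uniformly the $O(S)$ entries of $\Sigma_s$ that are not yet known. If these are right, we know $Q_j(x)$ for each endpoint $x$ of a new pin. For each such $x$ guess the mode with probability $1-\eps$, and otherwise guess uniformly. Conditional on $\LL$, minus the logarithm of the probability of success has mean $O(S\ell + \eps^{3/4}S_2\ell)$. By (E3) and \eqref{rowinfo},
\[
\E(\bar\iota' \mid \LL) \lesssim S\ell/\P(\LL) + \eps^{3/4}S_2\ell = o(S_2).
\]

From now on condition on $\LL$. All pins after the first $s$ are still independent random edges. Entropy is at most cross-entropy, so a new random vertex $x$ has $H(\xi'_x \mid \Sigma',\LL) \leq \E(\bar\iota' \mid \LL) = o(S_2)$. Hence a cross block between two new pins has entropy $o(1)$, given all other entries on the anchors and $s_2+2$ pins. Arguing as for \eqref{hb},
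\[
H(\Sigma_{2S^2} \mid p,\alpha,\LL) = o(S^4).
\]

The conditioned triple is admissible. We may take its anchors and its first $S^2$ pins from among the new pins, with fresh diagonal entries. By \eqref{woodbury}, its version of $\Sigma_{S^2}$ is determined by our $\Sigma_{2S^2}$ and those fresh entries. So it has $h(S^2) = o(S^4)$, contradicting Proposition~\ref{base}.
\end{proof}

\subsection{Full entropy}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Let $S = 4\lceil L^{K'}\rceil$ with $K'$ large in terms of $K$. Put $S_2 = \lceil S^{5/4}\rceil$ and $\tau = \lceil S^{3/2}\rceil$. Apply Proposition~\ref{master} with $T=\tau$ at the scales $S$ and $S_2$, using only the trivial upper bound for $F_t$. The average of $\bar\Lambda_t$ over $t<\tau$ is $O(S^{1/2}\ell)$ at the first scale and $O(S\ell)$ at the second. So for some $t<\tau$ the triple $(\Gamma_t,p,\alpha)$ satisfies the hypothesis of Lemma~\ref{dichotomy}, for suitable $s$ and $s_2$.

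Adding a pin to $\Sigma_{s'}$ adds $4a+4s'+3$ entries, with entropy deficit
\[
\delta(s') = (4a+4s'+3)\lambda - (h_t(s'+1) - h_t(s')).
\]
This is nondecreasing in $s'$, because conditioning reduces entropy. By Lemma~\ref{dichotomy},
\[
\delta(s) \leq 2(N\lambda - H(\xi_v \mid \Sigma_s)) + \Lambda_t(s) + 3\ell \lesssim S^{39/40}\ell.
\]
Therefore $h_t(s') \geq 2s'^2\lambda - CS^{79/40}\ell$ for all $s' \leq S$.

It remains to return to time $0$. Proposition~\ref{master} at scale $S/4$ gives $F_0 \geq F_t - C\tau\ell - SL^8$. So for some $s' \in [S/4,S]$,
\[
h_0(s') \geq 2s'^2\lambda - CS^{79/40}\ell.
\]
By \eqref{hb}, every $s_0 \leq L^K$ satisfies
\[
b(s_0) \geq 4\lambda - CS^{-1/40}\ell - C(s_0+a)\ell/S \geq 4\lambda - L^{-K}.
\]
This completes the proof of Theorem~\ref{uniform}, and with it the proofs of Theorems~\ref{local} and~\ref{main}.
\end{proof}

\end{document}
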